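\documentclass{article}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\Reg}{\mathscr{R}}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{cor}{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\title{Buildings and K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We describe the actions of K\"ahler groups on buildings of arbitrary type. Apart from a contribution of Euclidean buildings, they all come virtually from holomorphic maps to Riemann surfaces and from Abelian quotients. As an application, Kac--Moody groups over finite fields, of irreducible, non-spherical and non-affine type, are not K\"ahler.
\end{abstract}

\section{Introduction}

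Fundamental groups of compact K\"ahler manifolds are called {\it K\"ahler groups}; a standard reference is~\cite{abckt}. Their actions on buildings have been studied mostly in two situations. Gromov and Schoen~\cite{gs} dealt with trees and Euclidean buildings. Py~\cite{py} dealt with thin buildings, that is, with homomorphisms to Coxeter groups. Here we treat all buildings, with no restriction on the Weyl group and no local finiteness assumption.

Let us fix the terminology. A {\it hyperbolic $2$-orbifold} $\Sigma$ is the quotient of the unit disc by a cocompact Fuchsian group, denoted by $\pi_1^{orb}(\Sigma)$. A {\it fibration} of a compact complex manifold $X$ is a surjective holomorphic map with connected fibers onto a curve. When the target is an orbifold $\Sigma$, we require that it lift to a holomorphic map from the universal cover $\wX$ to the disc. It then induces a surjection $\pi_1(X)\to\pi_1^{orb}(\Sigma)$.

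Let $(W,S)$ be a Coxeter system with $S$ finite. Its {\it special subgroups} are the groups $W_J=\langle J\rangle$ for $J\subset S$, and the {\it rank} of $W_J$ is the cardinality of $J$. As in~\cite{py}, {\it Euclidean} means irreducible affine. A building $\Delta$ of type $(W,S)$ has a ${\rm CAT}(0)$ realization $|\Delta|$, recalled in Section~\ref{rappels}. All our actions on buildings preserve types; this can always be arranged by passing to a subgroup of finite index. A group acting on $\Delta$ is {\it elliptic} if it fixes a point of $|\Delta|$, or equivalently if it stabilizes a spherical residue. It is {\it locally elliptic} if its finitely generated subgroups are elliptic.

Our main result is the following.

\begin{main}\label{main}
Let $X$ be a compact K\"ahler manifold whose fundamental group acts on a building $\Delta$ of type $(W,S)$. There exist a finite cover $X_0\to X$ with fundamental group $\Gamma_0$, fibrations $p_i:X_0\to\Sigma_i$ onto hyperbolic $2$-orbifolds ($1\le i\le N$), and actions of $\Gamma_0$ on buildings $E_1,\ldots,E_M$ whose Weyl groups are Euclidean special subgroups of $W$ of rank at least $3$, with the following property. If a finitely generated subgroup of the kernel of
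\begin{equation}\label{product}
\Gamma_0\to(\Gamma_0)_{\rm ab}\times\pi_1^{orb}(\Sigma_1)\times\cdots\times\pi_1^{orb}(\Sigma_N)
\end{equation}
is elliptic on every $E_j$, then it is elliptic on $\Delta$.

In particular, if $W$ has no Euclidean special subgroup of rank at least $3$, the kernel of~\eqref{product} is locally elliptic on $\Delta$.
\end{main}

The last assumption holds for instance when $W$ is Gromov hyperbolic or right-angled, or when none of its exponents $m_{s,t}$ equals $3$, $4$ or $6$. For such $W$, if no finite cover of $X$ has positive first Betti number, then $\pi_1(X)$ has a fixed point in every building of type $W$.

Theorem~\ref{main} will be deduced from a sharper statement about irreducible buildings. In it, $W$ may have Euclidean special subgroups, and a single fibration of $X$ itself suffices.

\begin{main}\label{irred}
Let $X$ be a compact K\"ahler manifold and let $\Gamma=\pi_1(X)$ act on a building $\Delta$ of type $(W,S)$. Assume that $W$ is irreducible, that it is not Euclidean of rank at least $3$, and that $\Gamma$ stabilizes no proper residue. Then one of the following holds.
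\begin{enumerate}
\item Some finite index subgroup of $\Gamma$ has a locally elliptic commutator subgroup.
\item There is a fibration $p:X\to\Sigma$ onto a hyperbolic $2$-orbifold such that the kernel of $p_*:\Gamma\to\pi_1^{orb}(\Sigma)$ is locally elliptic.
\end{enumerate}
If $\Gamma$ fixes no point of the visual boundary of $|\Delta|$, one can replace ``locally elliptic'' by ``elliptic''.
\end{main}

For trees this is the theorem of Gromov and Schoen. Py proved that for every homomorphism $\varphi$ from $\pi_1(X)$ to a Coxeter group, there are a finite cover and fibrations such that $\varphi$ is trivial on the kernel of~\eqref{product}. This is Theorem~A of~\cite{py}, and it is one of the ingredients of our proof. Locally finite right-angled buildings fall under the work of Delzant and Py on cubical complexes~\cite{dp}. Harmonic maps into buildings whose apartments are real hyperbolic spaces were studied by Daskalopoulos, Mese and Vdovina~\cite{dm,dmv}, and are known to be pluriharmonic when the domain is compact K\"ahler.

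The first two corollaries extend to buildings some of the applications given in~\cite{py}. By a {\it surface group} we mean the fundamental group of a closed orientable surface of genus at least $2$.

\begin{cor}\label{free}
Assume that $W$ has no Euclidean special subgroup of rank at least $3$, and let $\Delta$ be a building of type $(W,S)$. A K\"ahler group acting freely on $|\Delta|$ virtually embeds into a direct product of surface groups and a free Abelian group. If the action is also cocompact, the group is virtually such a product.
\end{cor}

\begin{cor}\label{ball}
For $\Delta$ as in Corollary~\ref{free} and $n\ge2$, a cocompact lattice of ${\rm PU}(n,1)$ has no action on $|\Delta|$ with finite stabilizers.
\end{cor}

The third corollary has no counterpart for thin buildings.

\begin{cor}\label{km}
Let $G$ be a split Kac--Moody group over a finite field whose Weyl group is irreducible, infinite and not Euclidean. Let $\overline G$ be its image in the automorphism group of its positive building. If $X$ is a compact K\"ahler manifold, every surjection $\pi_1(X)\to\overline G$ factors through a fibration of $X$ onto a hyperbolic $2$-orbifold. Neither $G$ nor $\overline G$ is a K\"ahler group.
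\end{cor}

Many of the groups $\overline G$ are finitely presented, simple and have property (T)~\cite{cr}. Such groups have no nontrivial linear representation and no unbounded action on a tree or a Hilbert space. The usual obstructions to being K\"ahler therefore say nothing about them, nor does the study of ends by which Thompson's simple groups were excluded~\cite{nr}.

The idea of the proof is to pass from the building to its Weyl group. Away from a small set, an equivariant pluriharmonic map $f:\wX\to|\Delta|$ locally takes its values in an apartment. Continuing these local pieces analytically, we obtain a ramified cover $X'\to X$ and a homomorphism $\pi_1(X')\to W$. For Euclidean buildings this is the spectral cover used by Katzarkov, Zuo and Eyssidieux~\cite{katzarkov,zuo,eyssidieux}. Py's theorem applies to the new homomorphism. Together with results of Caprace and Fujiwara~\cite{cf}, it shows that $f$ has complex rank at most one, and this property no longer refers to $X'$.

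Section~\ref{rappels} collects the facts we need about buildings and harmonic maps. The space $|\Delta|$ is in general not covered by the regularity theories of~\cite{gs,dm}, so we prove in Section~\ref{bochner} the version of the Siu--Sampson formula that we need. The theorems and their corollaries are proved in Section~\ref{proofs}.

\section{Buildings and harmonic maps}\label{rappels}

We view a building $\Delta$ as a set of chambers with a Weyl distance $\delta:\Delta\times\Delta\to W$, see~\cite{ab}. Let $K$ be the Davis chamber of $(W,S)$, with mirrors $(K_s)_{s\in S}$. For $z\in K$ the set $S(z)=\{s: z\in K_s\}$ generates a finite group. The {\it Davis realization} $|\Delta|$ is the quotient of $\Delta\times K$ in which $(c,z)$ and $(c',z)$ are identified when $\delta(c,c')\in W_{S(z)}$. It is a piecewise Euclidean ${\rm CAT}(0)$ simplicial complex with finitely many shapes, and its apartments are isometric copies of the Davis complex $|W|$~\cite[Ch.~12 and~18]{davis}. The projection
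$$\tau:|\Delta|\to K$$
is invariant under automorphisms, has discrete fibers and is isometric on each simplex.

\begin{lemma}\label{local}
Let $z\in K$ and $I=S(z)$. Let $V$ be the reflection representation of $W_I$ and $V^+=V/W_I$ its Weyl chamber. The point $z$ has a neighborhood $N$ in $K$ which is the metric product of a ball about $0$ in $V^+$ and a neighborhood $K'$ of $z$ in $\bigcap_{s\in I}K_s$. Each component of $\tau^{-1}(N)$ is the product of $K'$ and a ball about the apex in the Euclidean cone $E$ over a spherical building of type $I$. On it, $\tau=(\tau_I,{\rm id})$, where $\tau_I:E\to V^+$ restricts to the quotient map $V\to V^+$ on each apartment.
\end{lemma}
{\it Proof.} The chamber $K$ is a union of blocks, indexed by the subsets $J$ with $W_J$ finite. In the reflection representation of $W_J$, the block is defined by inequalities $\langle\alpha_s,\cdot\rangle\ge0$ and $\langle\varpi_s,\cdot\rangle\le c_s$ for $s\in J$, where the $\alpha_s$ are the simple roots and the $\varpi_s$ the fundamental weights. The face $\langle\alpha_s,\cdot\rangle=0$ lies in $K_s$, and the face $\langle\varpi_s,\cdot\rangle=c_s$ is disjoint from $K_s$. So the faces of the second kind through $z$ have $s\notin I$, and for these $\varpi_s$ is orthogonal to the span $V$ of the roots indexed by $I$. Hence all blocks containing $z$ split near $z$, in a compatible way. The rest follows from the definition of $|\Delta|$.\hfill$\Box$

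\medskip

The cone $E$ is a Euclidean building, and $E=V$ when $\Delta=W$.

We fix a torsion-free normal subgroup $W_0$ of finite index in $W$. It acts freely on $|W|$. If $H$ is a wall of $|W|$ and $g\in W_0$, then $gH$ and $H$ are equal or disjoint~\cite[Lemma~1]{janusz}. Conjugates of special subgroups are called {\it parabolic}. If $W$ is irreducible and infinite, its proper parabolic subgroups have infinite index~\cite{deodhar}. We will use Py's theorem in the following form.

\begin{prop}\label{coxeter}
Assume that $W$ is irreducible, infinite and not Euclidean. Let $X$ be a compact K\"ahler manifold and $\varphi:\pi_1(X)\to W_0$ a homomorphism whose image lies in no proper parabolic subgroup of $W$. After replacing $X$ by a finite cover, either $\varphi$ has cyclic image, or $\varphi$ is trivial on the fundamental group of the smooth fibers of some fibration of $X$.
\end{prop}
{\it Proof.} By~\cite[Corollary~4.3]{cf}, the image of $\varphi$ contains an element whose parabolic closure has finite index in $W$, hence equals $W$. By~\cite[Proposition~4.5]{cf}, this element is a rank one isometry of $|W|$. Pass to the cover $X_0$ given by~\cite[Theorem~A]{py}, and set $\Lambda=\varphi(\Gamma_0)$. This group is torsion-free, acts properly on $|W|$ and contains a rank one isometry. So it is cyclic or acylindrically hyperbolic~\cite{sisto,osin}.

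Assume the latter. Nontrivial normal subgroups of $\Lambda$ are acylindrically hyperbolic, hence are neither Abelian nor direct products of two infinite groups~\cite[Corollaries~1.5 and~7.3]{osin}. Thus two nontrivial normal subgroups of $\Lambda$ never commute. Let $A_0=[\Gamma_0,\Gamma_0]$ and $A_i=\ker(p_i)_*$. If all the groups $\varphi(A_i)$ were nontrivial, their iterated commutator would be nontrivial. But it is contained in $\varphi(\bigcap_i A_i)=\{1\}$. Hence $\varphi(A_i)=\{1\}$ for some $i$, and $i\ne0$ because $\Lambda$ is not Abelian.\hfill$\Box$

\medskip

A map $f$ from a Riemannian manifold to a complete ${\rm CAT}(0)$ space is {\it harmonic} if it locally minimizes the energy of Korevaar and Schoen~\cite{ks1}. It is then locally Lipschitz. It has a pull-back tensor $\pi=\pi_f$, whose trace $e$ is the energy density. We write $\nabla^2$ for the Laplacian, and use the following known facts.

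\begin{enumerate}
\item[(H1)] The distance between two harmonic maps is subharmonic, and so is the distance from a harmonic map to a closed convex set~\cite[\S2]{ks1}. In particular, a Lipschitz map which is harmonic outside a closed set of zero capacity is harmonic.
\item[(H2)] On the universal cover of a closed manifold, two harmonic maps $f_1,f_2$ which are equivariant for the same action have the same pull-back tensor. Indeed, their distance is constant by (H1). If one moves each toward the other by the fraction $t\chi$, where $\chi\ge0$ is a cut-off function, the quadrilateral comparison of~\cite[\S2.1]{ks1} shows that the sum of the energies changes by at most $-2t\int\chi\sum_j(|df_1(X_j)|-|df_2(X_j)|)^2+O(t^2)$, for any orthonormal frame $(X_j)$.
\item[(H3)] If the fundamental group of a closed manifold acts on a finite-dimensional complete ${\rm CAT}(0)$ space with no fixed point at infinity, there is an equivariant map of least energy. See~\cite[\S2.2]{ks2}; the finite rank condition required there holds by~\cite[Theorem~1.3]{cl}.
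\item[(H4)] Locally, $\nabla^2 e$ is bounded below by a constant in the sense of distributions~\cite[Theorem~1]{freidin}.
\item[(H5)] Suppose that the domain is connected and that the target is a Euclidean cone. Let $R$ be the distance from $f$ to the apex. Then $\nabla^2(R^2)=2e$, and either $R\equiv0$ or $R$ vanishes to finite order at every point~\cite[\S\S2--3]{gs}.
\item[(H6)] If the target is a Euclidean building, not necessarily locally finite, then $f$ locally takes its values in an apartment outside a closed set of Hausdorff codimension at least $2$. See~\cite{gs} and~\cite[Theorem~1.1]{bdm}.
\end{enumerate}

We say that a map defined on a complex manifold is {\it pluriharmonic} if it is harmonic for every K\"ahler metric defined on an open subset. For Euclidean targets this is the usual notion. The distance from such a map to a point is plurisubharmonic, since it is subharmonic for all constant Hermitian metrics in a chart.

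The next lemma allows us to ignore fixed points at infinity.

\begin{lemma}\label{limit}
Let $X$ be a closed manifold and let $\Gamma=\pi_1(X)$ act on a building $\Delta$. There is an action of $\Gamma$ on a building $\Delta^*$ of the same type such that:
\begin{enumerate}
\item for every metric on $X$ there is an equivariant map $\wX\to|\Delta^*|$ of least energy;
\item if a finitely generated subgroup of $\Gamma$ stabilizes a residue of type $J$ in $\Delta^*$, then it stabilizes a residue of type $J$ in $\Delta$.
\end{enumerate}
If $\Gamma$ fixes no point at infinity of $|\Delta|$, one can take $\Delta^*=\Delta$.
\end{lemma}
{\it Proof.} Let $(y_j)$ be a sequence in $|\Delta|$ along which each element of $\Gamma$ has bounded displacement, and fix a nonprincipal ultrafilter. Consider the sequences of chambers staying at bounded distance from $(y_j)$, modulo equality almost everywhere. With the limit of the Weyl distances they form a building $\Delta'$ of type $(W,S)$, on which $\Gamma$ acts. The distance between $(c,z)$ and $(c',z')$ depends only on $\delta(c,c')$, $z$ and $z'$, and $K$ is compact. So $|\Delta'|$ is the ultralimit of $(|\Delta|,y_j)$. Moreover $\Delta'$ has property~2: if $\gamma_1,\ldots,\gamma_r$ stabilize the $J$-residue of $(c_j)$, then for almost every $j$ all the $\delta(c_j,\gamma_ic_j)$ lie in $W_J$.

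Suppose now that $\Gamma$ preserves a closed convex subset $C\times\R^k$ of $|\Delta|$ and its splitting, and acts by translations on $\R^k$. This is true with $k=0$. If $\Gamma$ fixes the endpoint of a ray $r$ in $C$, apply the construction above with $y_j=(r(j),0)$. In the ultralimit of $C$ the ray becomes a line, parallel to all its $\Gamma$-translates. Its parallel set has the form $C'\times\R$, and $\Gamma$ acts by translations on $\R$. So in $|\Delta'|$ we are in the same situation with $k+1$ instead of $k$.

Since $k\le\dim K$, finitely many steps lead to a building $\Delta^*$ in which $\Gamma$ fixes no point at infinity of $C$. Maps of least energy to $C$ and to $\R^k$ exist by (H3) and by Hodge theory. Together they give a map of least energy to $|\Delta^*|$, because projecting onto a convex set does not increase energy.\hfill$\Box$

\section{A Bochner formula}\label{bochner}

From now on $X$ is a compact K\"ahler manifold with K\"ahler form $\omega$ and fundamental group $\Gamma$. Both theorems are trivial for curves, so we assume that $n=\dim_\C X\ge2$.

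In this section $\Gamma$ acts by simplicial isometries on a piecewise Euclidean ${\rm CAT}(0)$ simplicial complex $Y$ with finitely many shapes. A point is {\it regular} for a harmonic map $f:\wX\to Y$ if one of its neighborhoods is mapped into a single open simplex. On the open set $\Reg$ of regular points $f$ is smooth, and we compute with Euclidean coordinates on the simplices.

\begin{prop}\label{sampson}
Let $f:\wX\to Y$ be an equivariant harmonic map. Then $\Reg$ has full measure and $dd^cf=0$ on $\Reg$. The bounded semipositive $(1,1)$-form $\theta=\langle df\wedge d^cf\rangle$ is closed on $X$, and $Q=\langle\partial f,\partial f\rangle$ extends to a holomorphic section of $S^2T^*X$.
\end{prop}
{\it Proof.} Following Siu and Sampson~\cite{siu,sampson}, consider on $\Reg$ the form
$$\eta=\langle d^cf\wedge dd^cf\rangle\wedge\omega^{n-2}.$$
As $f$ is harmonic, the components of $dd^cf$ are primitive $(1,1)$-forms. Hence $d\eta=-c\,|dd^cf|^2\omega^n$ on $\Reg$, with $c>0$. We must show that the complement of $\Reg$ does not contribute to $d\eta$.

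\smallskip

{\it Step 1: the regular set.} Suppose that $f(x)$ lies in an open $k$-simplex $\sigma$. On a small connected neighborhood $U$ of $x$ we have $f=(u,v)$, where $u:U\to\R^k$ is harmonic, hence smooth, and $v$ is a harmonic map to the Euclidean cone over the link of $\sigma$. Let $R=|v|$ be the distance to the apex and $Z=\{R=0\}=U\cap f^{-1}(\sigma)$.

At a density point of $Z$, the mean value inequality for the subharmonic function $R^2$ gives $\sup_{B_t}R\le o(1)\sup_{B_{2t}}R$ as $t\to0$. So $R$ vanishes there to infinite order. By (H5), either $Z=U$ or $Z$ has measure zero. The image of $f$ is separable, so it meets only countably many open simplices. It follows that $\Reg$ has full measure.

Put $G=1+|\nabla df|$ on $\Reg$. By (H4), the bounded function $e$ is locally the sum of a subharmonic function and a smooth one. Hence $e\in W^{1,2}_{loc}$ and $\nabla^2e$ is a Radon measure. On $\Reg$ the Eells--Sampson formula reads $\frac12\nabla^2e=|\nabla df|^2+\langle{\rm Ric},\pi\rangle$. Therefore $G\in L^2_{loc}(\wX)$.

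Call a $(2n-1)$-form with $L^2_{loc}$ coefficients {\it good} if its distributional differential is in $L^1_{loc}$. If a good form is smooth on $\Reg$, this differential is the pointwise one. Good forms can be multiplied by bounded $W^{1,2}_{loc}$ functions, and the Leibniz rule holds. We claim that
\begin{equation}\label{claim}
\pi\in W^{1,2}_{loc}\quad\hbox{and}\quad\eta\hbox{ is good.}
\end{equation}
We prove this near $x$ by descending induction on $k$. There is nothing to do if $Z=U$. So we assume that $Z$ has measure zero and that~\eqref{claim} holds on $U\setminus Z$. The quantities $\pi$, $e$ and $\eta$ are the sums of the corresponding ones for $u$ and for $v$, and $u$ is smooth. In Steps 2 to 4 they therefore refer to $v$. We shrink $U$ freely, and $C$ denotes various constants.

\smallskip

{\it Step 2: $\pi\in W^{1,2}(U)$.} Let $\rho=R^2/2$. Since $\nabla^2\rho=e\in W^{1,2}$, we have $\rho\in W^{3,2}$. Set $b={\rm Hess}\,\rho-\pi$. On $\Reg\setminus Z$ we have $b=\langle v,\nabla dv\rangle$, so that
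\begin{equation}\label{bbound}
|b|\le RG.
\end{equation}
By induction $b\in W^{1,2}_{loc}(U\setminus Z)$. Its gradient is in $L^2(U)$, because $|\nabla\pi|\le CG$ on $\Reg$. Let $\chi_t=\min(1,(R/t-1)_+)$. Then $\chi_tb\in W^{1,2}(U)$, and~\eqref{bbound} gives $|\nabla(\chi_tb)|\le|\nabla b|+CG$. Letting $t\to0$, we find that $b$, and hence $\pi$, belongs to $W^{1,2}(U)$.

\smallskip

{\it Step 3: $\pi$ has rank at most one quasi-everywhere on $Z$.} Let $x\in Z$ be a Lebesgue point of $\pi$, with value $P$, such that $t^{2-2n}\int_{B(x,t)}G^2\to0$. This excludes only a set of zero capacity~\cite[\S\S2.4.3, 4.7, 4.8]{eg}. Since $R\le Ct$ on $B(x,t)$, the mean of $|b|$ on this ball tends to $0$ by~\eqref{bbound}.

In normal coordinates at $x$, the functions $\rho_t(y)=t^{-2}\rho(ty)$ are thus uniformly Lipschitz on the unit ball, are nonnegative, vanish at $0$, and have Hessians converging to $P$ in $L^1$. So they converge uniformly to $\frac12P(y,y)$. In particular $Z$ is tangent at $x$ to the kernel of $P$. The points $x$ where $P$ has rank at least $2$ are therefore covered by countably many Lipschitz graphs of dimension $2n-2$. They form a set of zero capacity.

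Let $w=|\Lambda^2dv|$, so that $w^2=\frac12(e^2-|\pi|^2)$. We have shown that $w^2$ is a bounded $W^{1,2}$ function whose precise representative vanishes quasi-everywhere on $Z$. Note also that $|d(w^2)|\le CwG$.

\smallskip

{\it Step 4: $\eta$ is good on $U$.} Let $(X_j)$ be a smooth orthonormal frame, $s_j=dv(X_j)$ and $\xi_j=\langle s_j,d^cv\rangle$. The coefficients of $\xi_j$ are linear in $\pi$, so they are bounded and in $W^{1,2}(U)$. Hence
$$\zeta=\sum_j\xi_j\wedge d\xi_j\wedge\omega^{n-2}$$
is good on $U$, with $d\zeta=\sum_jd\xi_j\wedge d\xi_j\wedge\omega^{n-2}$. On $\Reg$, dropping the index $j$ and writing $v^a$, $s^a$ for the coordinates of $v$ and $s$, we have
$$|s|^2\langle d^cv\wedge dd^cv\rangle-\xi\wedge d\xi=\sum_{a,b}s^b(s^bd^cv^a-s^ad^cv^b)\wedge dd^cv^a+\sum_{a,b}s^a\,ds^b\wedge d^cv^a\wedge d^cv^b.$$
Each term on the right contains a $2\times2$ minor of $dv$. Since $\sum_j|s_j|^2=e$, the form $\beta=e\eta-\zeta$ satisfies
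$$|\beta|\le CwG.$$
It is good on $U\setminus Z$, and its pointwise differential satisfies $|d\beta|\le CG^2$.

Let $a$ be a test function on $U$ and $\lambda_t=\min(1,w^2/t^2)$. By Step 3 and~\cite[Theorem~4.5]{hkm}, the bounded function $a\lambda_t$ belongs to $W^{1,2}_0(U\setminus Z)$. Hence
$$\int\lambda_t\,da\wedge\beta+\int a\,d\lambda_t\wedge\beta+\int a\lambda_t\,d\beta=0.$$
The middle integrand vanishes outside $\{0<w<t\}$ and is bounded by $CG^2$, so its integral tends to $0$ with $t$. Also $\lambda_t\beta\to\beta$, because $\beta=0$ where $w=0$. In the limit we see that $\beta$ is good on $U$. Thus $e\eta$ is good on $U$, and so is $\eta_t=e\eta/(e+t)$ for $t>0$.

Finally, $|\eta|$ and $|de|$ are both bounded by $C\sqrt e\,G$. Therefore
$$|d\eta_t|\le|d\eta|+\frac{t\,|de|\,|\eta|}{(e+t)^2}\le CG^2.$$
As $t\to0$, $\eta_t$ converges to $\eta$ in $L^2$ and $d\eta_t$ converges in $L^1$, by dominated convergence. So $\eta$ is good, and~\eqref{claim} is proved.

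\smallskip

{\it Step 5: conclusion.} The form $\eta$ descends to $X$ and is good, so $\int_Xd\eta=0$. Hence $dd^cf=0$ on $\Reg$. It follows that $d\theta=0$ and $\bar\partial Q=0$ on $\Reg$. These equations hold on $X$, because $\theta$ and $Q$ are linear in $\pi$ and so belong to $W^{1,2}$.\hfill$\Box$

\begin{prop}\label{pluri}
Assume that an equivariant map $\wX\to Y$ of least energy exists for every K\"ahler metric on $X$. Then the one associated with $\omega$ is pluriharmonic.
\end{prop}
{\it Proof.} Call it $f$. Let $\omega'$ be a K\"ahler form cohomologous to $\omega$, and $f'$ a map of least energy for $\omega'$. Up to a constant factor, the $\omega$-energy of $f$ is $\int_X\theta\wedge\omega^{n-1}$. The forms $\theta$ of $f$ and of $f'$ are closed, so
$$E_{\omega'}(f)=E_\omega(f)\le E_\omega(f')=E_{\omega'}(f').$$
Thus $f$ is harmonic for $\omega'$.

Now let $\omega_1$ be any K\"ahler form defined near a point $x$. Choose local potentials $\phi$ of $\omega$ and $\phi_1$ of $\omega_1$ which are comparable to $d(x,\cdot)^2$. For small $c,\varepsilon>0$, a regularized maximum of $\phi$ and $c\phi_1+\varepsilon$ defines a K\"ahler form $\omega'$ in the class of $\omega$ which equals $c\,\omega_1$ near $x$. So $f$ is harmonic for $\omega_1$ near $x$.\hfill$\Box$

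\section{Proofs}\label{proofs}

Let $\Gamma$ act on a building $\Delta$, and let $f:\wX\to|\Delta|$ be an equivariant pluriharmonic map. The map $\tau f$ is $\Gamma$-invariant, and we regard it as defined on $X$. We first replace the building by its Weyl group.

\begin{prop}\label{unfold}
There exist a compact K\"ahler manifold $X'$, a generically finite surjective holomorphic map $\psi:X'\to X$, a homomorphism $\varphi:\pi_1(X')\to W_0$ and a $\varphi$-equivariant pluriharmonic map $h:\wX'\to|W|$ such that $\tau h=\tau f\psi$. In particular $\pi_h=\psi^*\pi_f$.
\end{prop}
{\it Proof.} Call {\it lift} a pluriharmonic map from an open subset of $X$ to $|W|$ whose composition with $\tau$ is $\tau f$. Let $x\in X$ and $z=\tau f(x)$, and use the notation of Lemma~\ref{local}. On a small coordinate ball $U$ about $x$ we have $f=(f_1,f_2)$, with $f_1:U\to E$ and $f_2:U\to K'$ pluriharmonic. Up to the action of $W$, the lifts on a connected open subset of $U$ are exactly the maps $(g,f_2)$, where $g$ is a pluriharmonic map to $V$ such that
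\begin{equation}\label{fold}
\tau_Ig=\tau_If_1.
\end{equation}
If $g$ and $g'$ are two such maps, their domain is the union of the sets $\{g'=wg\}$ for $w\in W_I$. By analyticity $g'=wg$ for one $w$. Consequently, two lifts on a connected set differ by an element of $W$, and they are equal if they agree near one point. So the germs of lifts modulo $W_0$ form a finite covering of the open set $X^\circ\subset X$ over which lifts exist.

\smallskip

We claim that $U\setminus X^\circ$ is contained in a proper analytic subset $D$ of $U$. By (H6), there is a closed set $F\subset U$ of Hausdorff codimension at least $2$ outside of which $f_1$ locally takes its values in an apartment. Local solutions $g$ of~\eqref{fold} thus exist on $U\setminus F$. Their derivatives $\partial g$ define a bounded holomorphic map from $U\setminus F$ to the affine variety $(V\otimes\C)^n/W_I$. It extends holomorphically to $U$, because $F$ has zero $(2n-1)$-dimensional measure.

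Outside a proper analytic subset $D$, the extension lifts locally to $(V\otimes\C)^n$. On a ball $B\subset U\setminus D$ we get a holomorphic $1$-form $\alpha$ with values in $V\otimes\C$. Near each point of $B\setminus F$ it equals $\partial g$ for some solution $g$ of~\eqref{fold}. So $\alpha$ is closed, and $\alpha=\partial g_0$ for a pluriharmonic map $g_0:B\to V$. Adding a constant, we may assume that $g_0$ satisfies~\eqref{fold} near one point of $B\setminus F$. The set $B\setminus F$ is connected, and near each of its points there is a real analytic solution of~\eqref{fold}. So $g_0$ satisfies~\eqref{fold} on $B\setminus F$, and on $B$ by continuity. This proves the claim.

\smallskip

By the theorem of Grauert and Remmert, our finite covering extends uniquely to a normal ramified covering over each ball $U$. These extensions glue to a compact normal space, finite over $X$. Let $X'$ be a resolution of one of its components, obtained by blowing up. The map $\psi:X'\to X$ is projective, so $X'$ is K\"ahler.

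Evaluating germs gives a map $\psi^{-1}(X^\circ)\to|W|/W_0$. Let $U'\subset\psi^{-1}(U)$ be a connected open set. The group $W_0$ permutes freely the components of $\tau^{-1}(N)\subset|W|$, because their stabilizers in $W$ are finite. So on the connected set $U'\setminus\psi^{-1}(D)$ our map has the form $(g,f_2\psi)$, with $g$ single-valued, bounded and pluriharmonic. The map $g$ extends pluriharmonically to $U'$. The Lipschitz map $f_2\psi$ is pluriharmonic outside the critical set of $\psi$, hence everywhere by (H1).

We have obtained a pluriharmonic map $X'\to|W|/W_0$. Let $\varphi$ be the induced homomorphism and $h$ the induced map between universal covers. Then $\tau h=\tau f\psi$. The equality of the pull-back tensors follows, as $\tau$ is isometric on simplices.\hfill$\Box$

\begin{lemma}\label{parabolic}
Assume that $W$ is irreducible and infinite, and that $\Gamma$ stabilizes no proper residue. Then the image $\Lambda$ of $\varphi$ lies in no proper parabolic subgroup of $W$.
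\end{lemma}
{\it Proof.} The set $\tau f(X)$ meets every mirror $K_s$. Indeed, $\tau^{-1}(K\setminus K_s)$ is a disjoint union of open sets indexed by the residues of type $S\setminus\{s\}$. If it contained the connected set $f(\wX)$, one of these residues would be $\Gamma$-invariant.

Let $A=h(\wX')$, and let $W'$ be the group generated by the reflections whose walls meet $A$. The chambers containing a given point of $A$ lie in one $W'$-orbit. As $A$ is connected, all the chambers meeting $A$ lie in one orbit $W'w_0K$. Since $\tau(A)$ meets $K_s$, the group $W'$ contains $w_0sw_0^{-1}$, for every $s\in S$. Hence $W'=W$.

Let $P$ be a parabolic subgroup containing $\Lambda$. Let $H$ be a wall which meets $A$ and whose reflection is not in $P$. We claim that $A\subset H$. Choose a point $o$ in the interior of a chamber of a residue with stabilizer $P$. The orbit $Po$ lies on one side of $H$; call $H^-$ the closed half-space containing it. The set
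$$C=\bigcap_{g\in\Lambda}gH^-$$
is closed, convex and $\Lambda$-invariant. It contains $H$. Otherwise some wall $gH$, being disjoint from $H$, would separate $H$ from $Po$. Disjoint walls are at positive distance, so this would contradict the equality $d(Po,gH)=d(Po,H)$.

The function $d(h,C)$ descends to a subharmonic function on $X'$ which vanishes somewhere. So it vanishes identically, and $A\subset H^-$. Near a point of $h^{-1}(H)$, Lemma~\ref{local} shows that the signed distance from $h$ to $H$ is a harmonic function. It has constant sign and a zero, so it vanishes. Thus $h^{-1}(H)$ is open and closed, which proves the claim.

Let $P'$ be the group generated by the reflections in the walls which meet $A$ without containing it. By the claim, $P'\subset P$. The reflections in the walls containing $A$ generate a group which fixes $A$ pointwise. This group is finite and normalizes $P'$. Together with $P'$ it generates $W'=W$. So $P$ has finite index in $W$, and $P=W$.\hfill$\Box$

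\begin{prop}\label{rank}
Assume that $W$ is irreducible, infinite and not Euclidean of rank at least $3$, and that $\Gamma$ stabilizes no proper residue. Then $\theta\wedge\theta=0$.
\end{prop}
{\it Proof.} The assertion means that $\partial f$ has complex rank at most one on $\Reg$. This is clear if $W$ is infinite dihedral, since $|\Delta|$ is then a tree. Otherwise we apply Proposition~\ref{coxeter} to $\varphi$, as Lemma~\ref{parabolic} allows, and we replace $X'$ by the resulting finite cover. By Proposition~\ref{unfold}, it suffices to bound the rank of $\partial h$.

Suppose first that the image of $\varphi$ is cyclic. It translates along a geodesic line of $|W|$, and Hodge theory provides an equivariant harmonic map to this line. By (H2), $\pi_h$ has real rank at most one.

Suppose next that $\varphi$ is trivial on the fundamental group of the smooth fibers of a fibration of $X'$. Then $h$ is well defined on each such fiber. The distance from $h$ to any point of $|W|$ is plurisubharmonic on this compact manifold, hence constant. So $h$ is constant on the fibers, and $\partial h$ has rank at most one.\hfill$\Box$

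\medskip

We now return to $X$ and construct the fibration. The case of real rank one below is the argument used for trees in~\cite{gs,simpson}.

\begin{prop}\label{fibration}
If $\theta\wedge\theta=0$, then either some finite index subgroup of $\Gamma$ has an elliptic commutator subgroup, or there is a fibration $p:X\to\Sigma$ onto a hyperbolic $2$-orbifold such that $\ker p_*$ is elliptic.
\end{prop}
{\it Proof.} We may assume that $f$ is not constant. For $z\in K$, let $X_z\subset X$ be the fiber of $\tau f$ over $z$. Since $\tau$ has discrete fibers, $f$ is locally constant on the preimage of $X_z$ in $\wX$. We first show that the following condition implies the conclusion:
\begin{equation}\label{many}
\hbox{uncountably many of the sets $X_z$ contain a compact hypersurface.}
\end{equation}
Indeed, we then have infinitely many pairwise disjoint irreducible hypersurfaces with the same cohomology class, each contained in some $X_z$. By~\cite[Theorem~2]{pereira}, there is a fibration $p$ of $X$ which contracts one of them. Having the same class, they are all contracted by $p$. So one of them is a smooth fiber, and the image of its fundamental group in $\Gamma$ is elliptic. This image is the kernel of the map from $\Gamma$ onto the orbifold fundamental group of the base, marked by the multiple fibers~\cite{catanese}. If the orbifold is hyperbolic, we get the second alternative. If not, its fundamental group is virtually Abelian and we get the first one.

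As $\partial f$ has complex rank at most one, $df$ has real rank at most two on $\Reg$. We distinguish two cases.

\smallskip

{\it Case 1: $df$ has rank $2$ at some regular point $x$.} Near $x$, the map $\tau f$ is a submersion onto a small piece of surface $D$ in a simplex of $K$. Its fibers $L_z$ are complex hypersurfaces, and $\theta$ is the pull-back of a positive area form on $D$. For $z\in D$ and $t>0$, define on $X$
$$T_{z,t}=t^{-2}\big(1-d(\tau f,z)/t\big)_+\,\theta.$$
The factor in front of $\theta$ is Lipschitz, and its differential vanishes almost everywhere on the kernel of $\theta$. Since $\theta$ is closed and of rank at most one, $T_{z,t}$ is a closed positive current.

A ball of radius $t$ in $K$ meets $D$ in a set of area $O(t^2)$. By Fubini's theorem, the integral over $z\in D$ of the mass of $T_{z,t}$ is bounded independently of $t$. By Fatou's lemma, for almost every $z$ there is a sequence $t\to0$ along which $T_{z,t}$ converges to a closed positive current $T_z$. This current is supported in $X_z$, and it dominates $c\,[L_z]$ for some $c>0$. By Siu's theorem~\cite{siulelong}, the set where its Lelong number is at least $c$ is an analytic subset of $X$. This set contains $L_z$ and is contained in $X_z\neq X$. So~\eqref{many} holds.

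\smallskip

{\it Case 2: $df$ has rank at most $1$ on $\Reg$.} The holomorphic tensor $Q$ is then nonzero and of rank at most one. Let $X''$ be a K\"ahler resolution of a component of $\{a\in T^*X: a^2=Q\}$ which dominates $X$, and let $\nu:X''\to X$ be the projection. The tautological form is a holomorphic $1$-form $\alpha$ on $X''$, and $\nu^*\pi_f=4({\rm Re}\,\alpha)^2$ almost everywhere. So the Lipschitz map $f\nu$ is constant along every piecewise smooth path on which ${\rm Re}\,\alpha$ vanishes.

We use Simpson's Lefschetz theorem~\cite{simpson}; see also~\cite{delzant} for the K\"ahler case. It says that either $\alpha$ is pulled back by a fibration of $X''$, or the level sets of a primitive of ${\rm Re}\,\alpha$ on the universal cover of $X''$ are connected.

In the first case $\tau f\nu$ is constant on the fibers, and induces a nonconstant continuous map from the base to $K$. All but finitely many fibers are mapped by $\nu$ onto hypersurfaces, so~\eqref{many} holds. In the second case $f\nu$ is constant on the level sets. These are preserved by the commutator subgroup of $\pi_1(X'')$, whose image in $\Gamma$ therefore fixes $f(\wX)$ pointwise. As $\nu_*\pi_1(X'')$ has finite index in $\Gamma$, we get the first alternative.\hfill$\Box$

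\medskip

{\it Proof of Theorem~\ref{irred}.} If $W$ is finite, $\Gamma$ is elliptic. Otherwise let $\Delta^*$ be given by Lemma~\ref{limit}. Since $\Gamma$ is finitely generated, it stabilizes no proper residue of $\Delta^*$. By Proposition~\ref{pluri} there is an equivariant pluriharmonic map $\wX\to|\Delta^*|$. Propositions~\ref{rank} and~\ref{fibration} give one of the two alternatives, with a subgroup which is elliptic on $\Delta^*$. By Lemma~\ref{limit}, this subgroup is locally elliptic on $\Delta$. If there is no fixed point at infinity, we take $\Delta^*=\Delta$.\hfill$\Box$

\medskip

{\it Proof of Theorem~\ref{main}.} If the conclusion holds for a cover $X_0$, it holds for every finite cover of $X_0$, by Stein factorization of the $p_i$. We argue by induction on the rank of $W$.

If $W$ is reducible, $\Delta$ is a product of two buildings of smaller rank, and a subgroup is elliptic as soon as it is elliptic on both factors. We apply the induction hypothesis to the factors and take a common finite cover. If $\Gamma$ stabilizes a proper residue, we apply the induction hypothesis to this residue. If $W$ is Euclidean of rank at least $3$, we take $E_1=\Delta$. In all remaining cases Theorem~\ref{irred} applies, and gives the conclusion with $M=0$ and $N\le1$.\hfill$\Box$

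\medskip

{\it Proof of Corollaries~\ref{free} and~\ref{ball}.} If the action is free, Theorem~\ref{main} shows that the homomorphism~\eqref{product} is injective. This gives the virtual embedding. We finish as in~\cite{py}. If the action is cocompact, the group is of type ${\rm FP}_\infty$. By~\cite{bhms} it is virtually a product of surface groups and finitely generated free groups. No factor is free non-Abelian, by~\cite[Theorem~3]{jr}.

If a cocompact lattice of ${\rm PU}(n,1)$ acts with finite stabilizers, a torsion-free subgroup of finite index is K\"ahler and acts freely. So it virtually embeds into a product of surface groups and copies of $\Z$. As it contains no $\Z^2$, it virtually embeds into one factor. This is impossible, because its cohomological dimension is $2n\ge4$.\hfill$\Box$

\medskip

{\it Proof of Corollary~\ref{km}.} The group $\overline G$ has an irreducible BN-pair, and acts faithfully on the associated locally finite building $\Delta$. By Tits' lemma~\cite[Lemma~6.61]{ab}, a nontrivial normal subgroup of $\overline G$ is transitive on chambers. It then contains finitely many elements moving a given chamber to all its neighbors, and these generate a chamber-transitive group. So $\overline G$ has no nontrivial locally elliptic normal subgroup.

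Let $\pi_1(X)$ act on $\Delta$ through a surjection onto $\overline G$. It stabilizes no proper residue, so Theorem~\ref{irred} applies. In the first alternative we may take the finite index subgroup to be normal, and $\overline G$ would be virtually Abelian. This is false, since $W$ is a subquotient of $\overline G$. So the second alternative holds, and $\ker p_*$ has trivial image in $\overline G$.

Finally, for $w\in W$ the group $G$ contains a finite subgroup $U_w$ of order $q^{\ell(w)}$, where $q$ is the order of the field. It acts simply transitively on the chambers at Weyl distance $w$ from the base chamber. If $G$ or $\overline G$ were K\"ahler, all the groups $U_w$ would therefore embed into one group $\pi_1^{orb}(\Sigma)$. But the finite subgroups of a cocompact Fuchsian group have bounded order.\hfill$\Box$

\begin{rem}
{\rm Euclidean buildings must be excluded from Theorem~\ref{irred}. Let $C$ be a curve of genus at least $2$ and $\pi_1(C)\to{\rm SL}_2(\mathbb{Q}_p)$ a representation with dense image. The external tensor square makes $\pi_1(C\times C)$ act on the building of ${\rm SL}_4(\mathbb{Q}_p)$. There is no invariant proper residue, and neither alternative holds. Our proof breaks down at Proposition~\ref{coxeter}: for Euclidean $W$ the image of $\varphi$ is virtually Abelian, and may have rank greater than one.}
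\end{rem}

\end{document}
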